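\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{indentfirst}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\cone}{cone}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
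\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A stable equivalence of a block with abelian defect group\\ which does not lift to a derived equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}
Rouquier asked whether every stable equivalence of Morita type between blocks with abelian defect groups lifts to a derived equivalence. We show that the answer is no. For every prime $p\geq5$ and every power $q\geq19$ of $p$, we construct a stable autoequivalence of the non-principal block of $(\Z/q)^3\rtimes GL_2(3)$ such that none of its non-zero powers lifts.

The autoequivalence is given by a complex of $p$-permutation bimodules, and it is invisible on characters. The obstruction appears after deforming the block into cyclotomic Sergeev algebras. By Linckelmann's theorem a lift would follow the deformation, and it would then violate the monodromy of a family of four-dimensional modules.

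\section{Introduction}

Brou\'e's abelian defect group conjecture \cite{Broue} predicts that a block with abelian defect group is derived equivalent to its Brauer correspondent. Stable equivalences between the two blocks are much easier to find, since they can be glued from equivalences between blocks of local subgroups. Rouquier's inductive approach to the conjecture \cite{RouBlock}\cite{RouICM} is therefore to build a stable equivalence first and to lift it afterwards. In his 2006 ICM address he singled out the second step as the key one, and he asked whether it is always possible \cite[\S2.2.2]{RouICM}.

\begin{question}[Rouquier]
Let $A$ and $B$ be blocks with abelian defect groups over a large enough $p$-adic ring. Is every complex of $A$-$B$-bimodules which induces a stable equivalence isomorphic, in the stable category of bimodules, to one which induces a Rickard equivalence?
\end{question}

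Many particular stable equivalences have been lifted, for instance by Okuyama \cite{Okuyama} for $SL_2(p^n)$ and by Craven and Rouquier \cite{CR} for principal blocks with defect group of order $9$. The known failures lie outside the scope of the question. The principal $2$-block of $Sz(8)$ gives one with a non-abelian defect group (see \cite[\S2.2.2]{RouICM}). Dugas \cite{Dugas} constructed others for local symmetric algebras, and Li and Liu \cite{LiLiu} extended his construction; see \cite{LCLX} for the present situation for Brauer graph algebras. Dugas uses the fact that a local algebra has only the obvious derived autoequivalences. As far as we know, no failure has been found for a block with abelian defect group.

In this article we give one (Theorem \ref{main}). The block is the non-principal block of $(\Z/q)^3\rtimes GL_2(3)$, where $q\geq19$ is a power of a prime $p\geq5$. In particular the defect group can be elementary abelian of rank three. The stable equivalence is glued from a local derived equivalence, just as in the inductive approach. The block is its own Brauer correspondent, so Brou\'e's conjecture is not contradicted. We do not settle the restricted form of the question for principal blocks \cite[\S2.3.3]{RouICM}.

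Our starting point is the method by which Wong \cite{Wong}, following Okuyama, lifts a stable autoequivalence of the blocks of $SL_2(p^n)$. One tilts the block, follows the simple modules of the new algebra in the stable category, and uses a theorem of Linckelmann to recognise a Morita equivalence at the end. We apply this recognition step along a deformation of the block, and we use it to show that a lift cannot exist. A lift gives a tilting complex, and this complex extends to every deformation. Linckelmann's theorem then identifies the equivalence it defines on certain fibres. We join two of these descriptions by an irreducible curve and find that they disagree.

The local equivalence shifts one subcategory by two and leaves the quotient alone, in the manner of a perverse equivalence. It is a $\mathbb P^2$-twist in the sense of Huybrechts and Thomas \cite{HT}. Grant \cite{Grant} introduced such twists for projective modules over symmetric algebras, and we write ours as the twist of a functor from a polynomial ring, as Segal does \cite{Segal}. Inducing a local equivalence from a centraliser is Rouquier's construction \cite{RouBlock}, used for local twists in \cite[\S3.3]{CR}. The deformations come from Nazarov's affine Sergeev algebra \cite{Nazarov}, and our four-dimensional module is a form of the segment modules of \cite{HKS}.

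Throughout, $p\geq5$ is a prime and $q=p^a=2n+1\geq19$. We let $\cO$ be a complete discrete valuation ring of characteristic zero with perfect residue field $k$ of characteristic $p$, and we put $L=k((t))$. Modules are left modules unless stated otherwise. Complexes are cohomological, and tensor products of complexes are derived. A ring in a subscript denotes base change, so that $U_k$ is the reduction of $U$. The linear dual of $U$ is $U^*$.

\section{Categories and Equivalences}

In this section an algebra over a commutative ring $S$ is free of finite rank over $S$. A complex of bimodules is \emph{biperfect} if it is perfect as a complex of left modules and as a complex of right modules. Two bounded complexes are \emph{stably isomorphic} if they are isomorphic in the quotient of the bounded derived category by the perfect complexes. For complexes of $A$-$B$-bimodules this refers to the algebra $A\otimes B^{\op}$.

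Suppose that $S$ is a field or a complete discrete valuation ring, and that $A$ and $B$ are symmetric. Every biperfect complex $\Gamma$ is stably isomorphic to a bimodule which is projective on both sides. We say that $\Gamma$ \emph{induces a stable equivalence} if $\Gamma\otimes_B\Gamma^*$ and $\Gamma^*\otimes_A\Gamma$ are stably isomorphic to $A$ and $B$. The corresponding bimodule then gives a stable equivalence of Morita type. We say that $\Gamma$ \emph{lifts} if it is stably isomorphic to a two-sided tilting complex. A complex inducing a Rickard equivalence is a two-sided tilting complex, so Rouquier's question asks in particular that $\Gamma$ lift.

We use Nakayama's lemma in the following forms. Let $S$ be noetherian and local, and let $U$ be a bounded above complex of finitely generated projective modules over an $S$-algebra. If the reduction of $U$ is perfect, or acyclic, or has cohomology only in degrees $\leq m$, then the same holds for $U$. A perfect complex of $S$-modules whose reduction has cohomology only in degree $0$ is a free module in degree $0$.

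We also need three known theorems.

\begin{theorem}[Rickard {\cite[\S3]{RickardLift}}]\label{Rickard}
Let $\cA$ be an algebra over a complete noetherian local ring $S$. Let $T$ be a perfect complex over the reduction of $\cA$, with $\Hom(T,T[i])=0$ for $i\neq0$. Then $T$ is the reduction of a perfect complex $\cT$, which is unique up to isomorphism, and $\RHom(\cT,\cT)$ is a free $S$-module in degree $0$. If $T$ is a tilting complex, then so is $\cT$, and hence so is every base change of $\cT$.
\end{theorem}

\begin{theorem}[Keller {\cite[Theorem 2.1]{Keller}}]\label{Keller}
Let $K$ be a bounded complex of projective modules over an $S$-algebra $\cN$, with $\Hom(K,K[i])=0$ for $i<0$. Let $C$ be a ring over $S$ which is $S$-projective, of any rank, and let $C\to\End(K)^{\op}$ be a homomorphism, where endomorphisms are taken up to homotopy. Then there is a bounded above complex of $\cN$-$C$-bimodules, projective over $\cN$, which is quasi-isomorphic to $K$ compatibly with the actions of $C$. It is unique up to isomorphism in the derived category of bimodules.
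\end{theorem}

In particular a tilting complex with $S$-projective endomorphism ring is the restriction of a two-sided tilting complex. Two such two-sided complexes differ by an invertible bimodule.

\begin{theorem}[Linckelmann {\cite[Theorem 2.1]{Linckelmann}}]\label{Linck}
Let $A$ and $B$ be indecomposable non-simple symmetric $k$-algebras. Let $I$ be an $A$-$B$-bimodule without projective summands which induces a stable equivalence of Morita type. If this equivalence sends simple modules to simple modules, then $I$ is invertible.
\end{theorem}

\subsection{Lifts in a family}

The first result says that if a stable equivalence lifts, then so does every deformation of it.

\begin{proposition}\label{transport}
Let $\cA$ be a symmetric $k[[t]]$-algebra such that $\cA_k$ is indecomposable and not simple. Let $\Gamma$ be a biperfect complex of $\cA$-bimodules, and suppose that $\Gamma_k$ is stably isomorphic to a two-sided tilting complex $X$. Let $T$ be $X^{-1}$ viewed as a complex of left modules, and let $\cT$ be the tilting complex over $\cA$ with reduction $T$. Then $\Gamma$ is stably isomorphic to a two-sided tilting complex $\widetilde X$ such that $\widetilde X\otimes_{\cA}-$ is $\RHom(\cT,-)$ followed by a Morita equivalence.
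\end{proposition}

\begin{proof}
The algebra $\cB=\End(\cT)^{\op}$ is symmetric, by the Calabi--Yau property of perfect complexes over $\cA$. Its reduction is isomorphic to $\cA_k$. Let $Z$ be a two-sided tilting complex of $\cA$-$\cB$-bimodules which restricts to $\cT$. The two-sided tilting complex $X\otimes Z_k$ restricts on the left to $X\otimes T\cong\cA_k$, so it is an invertible bimodule. Hence $(\Gamma\otimes Z)_k$ induces a stable equivalence which sends simple modules to simple modules.

Let $I$ be a bimodule, projective on both sides and without projective summands, which is stably isomorphic to $\Gamma\otimes Z$. A projective summand of $I_k$ would lift to a pure embedding of a projective bimodule in $I$. This embedding would split, because $\cA\otimes\cB^{\op}$ is symmetric. So $I_k$ has no projective summand, and it is invertible by Theorem \ref{Linck}. By Nakayama's lemma $I$ is invertible. Take $\widetilde X=I\otimes Z^{-1}$.
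\end{proof}

In general a stable equivalence does not determine its lift. It does for the following algebras, as we see by following the simple modules again.

\begin{lemma}\label{faithful}
Let $R$ be a self-injective $L$-algebra with no simple projective module, and let $\Delta=L[w]/(w^2)$. Let $Z$ be a two-sided tilting complex of $(\Delta\otimes R)$-bimodules which is stably isomorphic to $\Delta\otimes R$. Then $Z$ is isomorphic to an invertible bimodule.
\end{lemma}

\begin{proof}
Let $T$ be the left restriction of $Z$. The complex $\RHom(T,T)$ is perfect over $\Delta$ and has cohomology only in degree $0$, so it is a free $\Delta$-module. Therefore $\overline T=L\otimes_\Delta T$ is a tilting complex over $R$. By uniqueness in Theorem \ref{Rickard} we have $T\cong\Delta\otimes\overline T$. So $Z$ differs by an invertible bimodule from $\Delta\otimes\overline Z$, where $\overline Z$ is a two-sided tilting complex of $R$-$R'$-bimodules for some algebra $R'$.

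Let $\Sigma'$ be a simple $R'$-module and put $U=\overline Z\otimes_{R'}\Sigma'$. By hypothesis $L\otimes U$ is stably isomorphic over $\Delta\otimes R$ to $L\otimes\Sigma$, for some simple $R$-module $\Sigma$. For an idempotent $e\in R$, multiplication by $e$ gives a functor to the stable category of $\Delta$. That category has a single indecomposable object $L\cong L[1]$, so
\begin{equation*}
\sum_i\dim eH^i(U)=\dim e\Sigma .
\end{equation*}
This holds for all $e$, and it follows that $U\cong\Sigma[j]$ for some $j$.

The minimal projective resolution of $L\otimes\Sigma$ is the tensor product of two infinite minimal resolutions, so its terms grow strictly. Thus $L\otimes\Sigma$ is not periodic, and $j=0$. Hence $\overline Z$ sends all simple modules to degree $0$. Being perfect over $R'$, it is concentrated in degree $0$, so it is an invertible bimodule.
\end{proof}

\subsection{A criterion for twists}

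The next lemma is a form of the usual spanning class argument for twist functors (c.f.\ \cite{HT}\cite{Grant}). We shall use it once in a derived category and once in a stable category.

\begin{lemma}\label{criterion}
Let $\cC$ be a thick subcategory of a triangulated category. Let $\Psi$ be an exact endofunctor of the ambient category, with a functor $\Psi^*$ which is both left and right adjoint to it. Let $\alpha:\mathrm{id}\to\Psi$ be a natural transformation, and let $\beta:\Psi^*\to\mathrm{id}$ be the composite $\Psi^*\to\Psi\Psi^*\to\mathrm{id}$ of $\alpha$ with the counit. Suppose that the cones of $\alpha_U$ and $\beta_U$ lie in $\cC$ for all $U$, and that $\Psi$ restricts to an autoequivalence of $\cC$. Then $\Psi$ is an equivalence.
\end{lemma}

\begin{proof}
The unit $\eta_U:U\to\Psi^*\Psi U$ satisfies $\beta_{\Psi U}\circ\eta_U=\alpha_U$, so its cone lies in $\cC$. Let $U'\in\cC$. Then $\Psi^*\Psi U'\in\cC$, and $\Psi$ is fully faithful on $\cC$, so the counit $\Psi^*\Psi U'\to U'$ of the other adjunction is an isomorphism. It follows that $\Hom(U',U)\to\Hom(\Psi U',\Psi U)$ is bijective, that is, $\Hom(U',\eta_U)$ is bijective. Thus the cone of $\eta_U$ lies in $\cC$ and is right orthogonal to $\cC$, so it is zero. Hence $\Psi$ is fully faithful. Its image is a triangulated subcategory containing $\cC$ and every $\Psi U$. The triangle on $\alpha_U$ shows that it contains $U$.
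\end{proof}

\section{Representations of the block and its deformations}

Let $\Cl$ be the Clifford algebra on anticommuting generators $c_1,c_2,c_3$ with $c_i^2=1$, and let $\Cl^{\ev}$ be its even part. The symmetric group $\fS_3=\langle s_1,s_2\rangle$ permutes the generators. In $\Cl\rtimes\fS_3$, the elements $c_1c_2$ and $c_2c_3$ generate together with $\fS_3$ a group
\begin{equation*}
E=Q_8\rtimes\fS_3\cong GL_2(3).
\end{equation*}
Write $z$ for its central involution. Let $P=\langle g_1,g_2,g_3\rangle\cong(\Z/q)^3$. The group $E$ acts on $P$ as follows: $\fS_3$ permutes the generators, while $c_ic_j$ inverts $g_i$ and $g_j$ and fixes the third generator.

\begin{definition}
Put $G=P\rtimes E$ and $A=\cO G\,(1-z)/2$.
\end{definition}

Since $P$ is a normal Sylow $p$-subgroup and $C_G(P)=P\times\langle z\rangle$, the algebra $A$ is a block with defect group $P$. It is the skew product $\cO P\rtimes(\Cl^{\ev}\rtimes\fS_3)$.

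\subsection{Sergeev algebras}

Let $B$ be a commutative ring in which $6$ is invertible, and let $b\in B$. The affine Sergeev algebra with parameter $b$ is generated over $B$ by $\Cl\rtimes\fS_3$ and commuting elements $x_1,x_2,x_3$, with relations
\begin{gather}
x_ic_i=-c_ix_i,\qquad x_ic_j=c_jx_i\ \ (j\neq i),\qquad s_ix_j=x_js_i\ \ (j\neq i,i+1),\notag\\
s_ix_i=x_{i+1}s_i-b(1+c_ic_{i+1}).\label{cross}
\end{gather}
Give the $c_i$ odd parity and the other generators even parity, and let $\cH(b)$ be the even subalgebra. Put $Z_B=B[x_1^2,x_2^2,x_3^2]^{\fS_3}$.

\begin{definition}
Let $x$ be a further variable, and give $x$ and the $x_i$ degree one. A polynomial $F\in Z_B[x]$ is \emph{admissible} if it is odd in $x$ and $F-x^q$ has total degree less than $q$. For such $F$ put
\begin{equation*}
A(b,F)=\cH(b)/(F(x_1)).
\end{equation*}
\end{definition}

If the coefficients of $F$ lie in $B$, this is the even part of a cyclotomic Sergeev algebra. We shall need coefficients in $Z_B$ to control the shape of one fibre.

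\begin{proposition}\label{basis}
Suppose that $B$ is a $k$-algebra or that $b=0$. Let $g$ run over a basis of $\Cl^{\ev}\rtimes\fS_3$.
\begin{enumerate}
\item The elements $x_1^{\alpha_1}x_2^{\alpha_2}x_3^{\alpha_3}g$ form a $B$-basis of $\cH(b)$, and $Z_B$ is central.
\item Those with all $\alpha_i<q$ form a $B$-basis of $A(b,F)$.
\item The algebra $A(0,F)$ is symmetric. It is the skew product of $\Cl^{\ev}\rtimes\fS_3$ with
\begin{equation*}
\cP=B[x_1,x_2,x_3]/(F(x_1),F(x_2),F(x_3)).
\end{equation*}
\end{enumerate}
\end{proposition}

\begin{proof}
For $b=0$ the bases and the skew product are clear, since $F(x_i)$ has leading term $x_i^q$. The coefficient of $(x_1x_2x_3)^{q-1}$ is an $E$-invariant symmetrising form on $\cP$, so $A(0,F)$ is symmetric.

Over an algebraically closed field of odd characteristic and for $b=1$, statement 1 is \cite[Theorems 14.2.2 and 14.3.1]{Kleshchev}. In the same setting, statement 2 for $F$ with scalar coefficients is \cite[Theorem 15.4.6]{Kleshchev}. Rescaling the $x_i$ gives the case of any $b\neq0$.

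Now let $b$ and the coefficients $a_j$ of $f=x^q+\sum_{j\text{ odd},\,j<q}a_jx^j$ be indeterminates over $k$. The listed elements span $\cH(b)$ by the defining relations. They span $A(b,f)$ as well, because $f(x_{i+1})-s_if(x_i)s_i$ has degree less than $q$. They are independent because they are so at the generic point, and centrality of $Z_B$ can also be checked there. By base change we obtain 1, and we obtain 2 for $f$ over $B[a_j]$.

Finally write $F=x^q+\sum\varphi_jx^j$ with $\varphi_j\in Z_B$ of degree less than $q-j$. Filter the $B[a_j]$-algebra $A(b,f)$ by degree, with $\deg a_j=q-j$ and $B$ in degree $0$. The rewriting above does not raise this degree, so the $B$-basis $\{a^\gamma x^\alpha g\}$ is compatible with the filtration. The central element $\delta_j=a_j-\varphi_j$ has leading term $a_j$. Hence $\{\delta^\gamma x^\alpha g\}$ is again a $B$-basis. The quotient by the $\delta_j$ is $A(b,F)$, which proves 2.
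\end{proof}

The block itself belongs to this family. The element $x_i=(g_i-g_i^{-1})/2$ generates $\cO\langle g_i\rangle$, by Nakayama's lemma. Its characteristic polynomial $F_\cO$ is odd and reduces to $x^q$. So
\begin{equation*}
A=A(0,F_\cO)\qquad\text{and}\qquad A_k=A(0,x^q).
\end{equation*}

\begin{notation}
For an algebra $A(0,F)$ over $B$ we let $\cN=\cP\rtimes\fS_3$. We put $x_0=(x_1+x_2+x_3)/3$, and we let $V$ be the two-dimensional representation of $\fS_3$ spanned by the $x_i-x_j$. The Koszul complex
\begin{equation*}
K=\bigl(\textstyle\bigwedge^2V\otimes\cP\to V\otimes\cP\to\cP\bigr)=\cN\otimes_{B[V]\rtimes\fS_3}B,
\end{equation*}
in degrees $-2,-1,0$ and with the diagonal action of $\fS_3$, is a perfect complex of $\cN$-modules.
\end{notation}

\subsection{A curve of modules}

For the rest of this section let
\begin{equation*}
B=k\bigl[b,(1+b)^{-1},(1+2b)^{-1}\bigr][u_1,u_2,u_3]\big/\bigl(u_i^2-(1+(i-1)b)(1+ib)\bigr)_{i=1,2,3}.
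\end{equation*}
As $p\geq5$, the elements $1+b$, $(1+b)(1+2b)$ and $(1+2b)(1+3b)$ are independent modulo squares in $k(b)^\times$. Therefore \emph{$B$ is a domain}. It has two points $\sigma_\pm:B\to k$, given by $b\mapsto0$ and $u_i\mapsto\pm1$ for all $i$. The completion of $B$ at $\sigma_-$ is $D=k[[b]]$, and $B\to D$ is injective. We write $\cH=\cH(b)$.

\begin{lemma}\label{segment}
There is an $\cH$-module $M=\Cl^{\ev}v$, free of rank $4$ over $B$, in which $x_iv=u_iv$ and
\begin{equation}\label{saction}
s_iv=\frac{(u_i+u_{i+1})+(u_i-u_{i+1})c_ic_{i+1}}{2(1+ib)}\,v .
\end{equation}
In particular $\fS_3$ acts on $v$ trivially at $\sigma_+$, and by the sign character at $\sigma_-$.
\end{lemma}

\begin{proof}
For $i=1,2$ put
\begin{equation*}
\tau_i=c_i-c_{i+1},\qquad\nu_i=\frac{u_ic_i-u_{i+1}c_{i+1}}{1+ib}.
\end{equation*}
The right hand side of (\ref{saction}) is $\frac12\tau_i\nu_iv$. From the relations of $B$ we get
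\begin{equation*}
\tau_i^2=\nu_i^2=2,\qquad\tau_1\tau_2+\tau_2\tau_1=\nu_1\nu_2+\nu_2\nu_1=-2 .
\end{equation*}
Define operators $x_i$ and $s_i$ on the free module $\Cl\,v$ by their values on $v$ and their commutation rules with the $c_j$. We must check the relations not involving these rules. Write each of them in the form $r=0$. In each case $rc_j=\pm c_{j'}r$ for some $j'$, so it is enough to check that $rv=0$.

For $c\in\Cl^{\ev}$ we have $s_i(c)=\frac12\tau_ic\tau_i$, and so $s_i(cv)=\frac12\tau_ic\nu_iv$. This gives $s_i^2v=v$. It also gives the braid relation, because $\tau_1\tau_2\tau_1=-2(\tau_1+\tau_2)=\tau_2\tau_1\tau_2$ and likewise for the $\nu_i$. The $x_j$ commute with each other, and $s_ix_jv=x_js_iv$ for $j\neq i,i+1$. Lastly
\begin{equation*}
(x_{i+1}s_i-s_ix_i)v=\frac{u_{i+1}^2-u_i^2}{2(1+ib)}(1+c_ic_{i+1})v=b(1+c_ic_{i+1})v,
\end{equation*}
which is (\ref{cross}). The even part of $\Cl\,v$ is the required module.
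\end{proof}

The algebra $Z_B$ acts on $M$ by the character $\chi:x_i^2\mapsto u_i^2$. We now choose an admissible polynomial which vanishes on every module with this central character. Put
\begin{equation*}
w_i=x_i^2-1,\qquad w_0=\tfrac13(w_1+w_2+w_3),\qquad y_i=w_i-w_0,\qquad d_j=y_1^j+y_2^j+y_3^j\quad(j=2,3).
\end{equation*}
Then $w_0,d_2,d_3\in Z_B$. With $y=x^2-1-w_0$, define
\begin{multline}\label{defF}
F=x\Bigl((x^2-1)^{n-3}\prod_{j=1}^3(x^2-u_j^2)+(w_0-\chi(w_0))^2\\+(d_3-\chi(d_3))\,y+(d_2-\chi(d_2))\bigl(y^2-\tfrac13d_2\bigr)\Bigr).
\end{multline}
This polynomial is admissible. It has the same specialisation $F_1$ at $\sigma_+$ and at $\sigma_-$. We put $A_1=A(0,F_1)$, and for the rest of this section $\cP$, $\cN$ and $K$ refer to $A_1$.

Let $\eps_\pm\in\cP$ be the primitive idempotent belonging to the point $\pm(1,1,1)$, and let $e_\pm$ be the sum of its four $E$-conjugates. Then $e_\pm$ is central in $A_1$ and $\eps_\pm A_1\eps_\pm=\eps_\pm\cN$. Multiplication by $\eps_\pm$ is a Morita equivalence from $e_\pm A_1$ to $\eps_\pm\cN$.

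\begin{lemma}\label{product}
We have $\eps_\pm\cN\cong k[w_0]/(w_0^2)\otimes R_1$, where $R_1$ is self-injective and has no simple projective module.
\end{lemma}

\begin{proof}
We have
\begin{equation*}
F_1(x_i)=x_i(w_i^n+w_0^2+h_i),\qquad\text{where}\quad h_i=d_3y_i+d_2\bigl(y_i^2-\tfrac13d_2\bigr).
\end{equation*}
Note that $\sum y_i=\sum h_i=0$. We claim that the $h_i$ have no common zero on the plane $\sum y_i=0$ except the origin. At a zero with distinct coordinates the vectors $(1)$, $(y_i)$, $(y_i^2)$ are independent, so $d_2=d_3=0$ and all $y_i$ vanish, a contradiction. At the point $(s,s,-2s)$ we have $h_1=-12s^4$. This proves the claim.

So the elements $w_0^2+h_i$ generate the ideal $J=(w_0^2,h_1,h_2)$ of $k[[w_1,w_2,w_3]]$, which is a complete intersection of degrees $2,4,4$. The quotient by $J$ has socle degree $7$. Hence $\mathfrak m^8\subseteq J$, where $\mathfrak m$ is the maximal ideal. As $n\geq9$, we get $w_i^n\in\mathfrak mJ$.

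At each of the two points the $x_i$ are units, and the $w_i$ are local coordinates permuted by $\fS_3$. By Nakayama's lemma, $\eps_\pm\cP=k[[w_1,w_2,w_3]]/J$. Take $R_1=\bigl(k[y_1,y_2]/(h_1,h_2)\bigr)\rtimes\fS_3$.
\end{proof}

The next two lemmas describe $M$ in terms of $K$ at the two points. At $\sigma_+$ it gives a complex built from $K$. At $\sigma_-$ it maps to a module which is orthogonal to $K$.

\begin{lemma}\label{plus}
Let $\widehat M=A(b,F)\otimes_{\cH}M$, the tensor product being derived. Its specialisation $\widehat M_+$ at $\sigma_+$ is a complex over $e_+A_1$, and
\begin{equation*}
\eps_+\widehat M_+\cong\cone\bigl(x_0-1:\eps_+K\to\eps_+K\bigr).
\end{equation*}
\end{lemma}

\begin{proof}
All of $\cH$, $A(b,F)$ and $M$ are free over $B$, so the tensor product commutes with specialisation. At $\sigma_+$ the module $M$ is induced from the module $kv$ of $k[x_1,x_2,x_3]\rtimes\fS_3$, on which the $x_i$ and $\fS_3$ act as $1$. Resolve $kv$ by the Koszul complex on $V$ and $x_0-1$.
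\end{proof}

\begin{lemma}\label{minus}
There is an $A(b,F)_D$-module $W$, free of finite rank over $D$, such that
\begin{enumerate}
\item $\Hom_{\cH_D}(M_D,W)\neq0$;
\item $W_-=W/bW$ is a module over $e_-A_1$, and $\RHom_{\cN}(K,\eps_-W_-)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\overline\cH$ be the quotient of $\cH_D$ by the central elements $\varphi-\chi(\varphi)$ for $\varphi\in Z_B$. It is free of finite rank over $D$, since $\cH$ is so over $Z_B$, and it acts on $M_D$. Expanding the identity $\prod_j(x_1^2-x_j^2)=0$ in powers of $x_1^2$ shows that $\prod_j(x_1^2-u_j^2)=0$ in $\overline\cH$. So $F(x_1)=0$ in $\overline\cH$ by (\ref{defF}), and $\overline\cH$ is a quotient of $A(b,F)_D$.

Let $e_{\sgn}\in k\fS_3$ be the idempotent of the sign character. Lift the idempotent $\eps_-e_{\sgn}$ of $\overline\cH/b\overline\cH$ to an idempotent $\theta\in\overline\cH$, and put
\begin{equation*}
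W=\Hom_D(\theta\overline\cH,D).
\end{equation*}
By adjunction $\Hom(M_D,W)=\Hom_D(\theta M_D,D)$. By Lemma \ref{segment}, $\theta M_D$ is free of rank one, because $\fS_3$ acts on $v$ by the sign at $\sigma_-$. This proves 1.

The module $\eps_-W_-$ is dual to the right module $\sgn\otimes C$. Here $C$ is the quotient of the completed local ring of $k[x_1,x_2,x_3]$ at $-(1,1,1)$ by the symmetric polynomials in the $w_i$ without constant term. These generate the same ideal as all the $\fS_3$-invariants in the maximal ideal. Using the local coordinates $x_i+1$ instead, we see that $C$ is the coinvariant algebra of $V$. It is the quotient of $k[V]$ by a regular sequence of two invariants, so $\fS_3$ acts trivially on $\Tor^{k[V]}_*(C,k)$. Now
\begin{equation*}
\RHom_{\cN}(K,\eps_-W_-)=\RHom_{k[V]\rtimes\fS_3}(k,\eps_-W_-).
\end{equation*}
The cohomology of this complex is dual to the $\fS_3$-coinvariants of $\sgn\otimes\Tor_*^{k[V]}(C,k)$, which are zero.
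\end{proof}

\section{A stable autoequivalence which does not lift}

We first build the autoequivalence from a twist along $K$. We then deform it, and finally we compare the two points of the curve.

\subsection{Construction}

Let $Q=\langle g_1g_2g_3\rangle$ and $P'=\langle g_1g_2^{-1},g_2g_3^{-1}\rangle$. Then $P=Q\times P'$, and $\fS_3$ acts trivially on $Q$. For the block $A$ we thus have
\begin{equation*}
\cN=\cO Q\otimes R,\qquad\text{where }R=\cO[P'\rtimes\fS_3].
\end{equation*}
Choose an $\fS_3$-equivariant map from $V$ to the augmentation ideal of $\cO P'$ whose image generates that ideal. Let $K'$ be its Koszul complex, a perfect complex over $R$.

The image of this map and the span of the $x_i-x_j$ are two minimal generating spaces of the same ideal of $\cO P$, namely the kernel of $\cO P\to\cO[P/P']$. They are therefore related by an equivariant automorphism of $V\otimes\cO P$. It follows that $K\cong\cO Q\otimes K'$.

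\begin{lemma}\label{Pobject}
We have $\Hom(K'_k,K'_k[i])=0$ for $i\neq0$, and $\End(K'_k)\cong k[\omega]/(\omega^3)$.
\end{lemma}

\begin{proof}
The algebra $kP'$ is the quotient of $k[V]$ by the $q$-th powers of the elements of $V$. These span a copy of $V$ in degree $q$. So $H^{-i}(K'_k)\cong\bigwedge^iV$, placed in internal degree $iq$.

The endomorphism complex of $K'_k$ is $(\bigwedge^\bullet V^*\otimes K'_k)^{\fS_3}$. It has a spectral sequence starting from the spaces $\Hom_{\fS_3}(\bigwedge^jV,\bigwedge^iV)$, in total degree $j-i$. The three exterior powers of $V$ are absolutely irreducible and pairwise non-isomorphic. So the cohomology lies in degree $0$, and it has dimension one in each of the internal degrees $0$, $q-1$ and $2(q-1)$.

Thus $\End(K'_k)$ is a local algebra of dimension three. It is symmetric because $R_k$ is symmetric, so its radical does not have square zero.
\end{proof}

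Represent $\omega$ by a chain map of $K'_k$. By Nakayama's lemma the endomorphism complex of $K'$ is a sum of a free module in degree $0$ and a contractible complex. So we may lift $\omega$ to a chain map of $K'$, which we again call $\omega$. Put $K'^\vee=\Hom_R(K',R)\cong K'^*$ and
\begin{equation*}
Y'=\cone\bigl(\omega\otimes1-1\otimes\omega:K'\otimes K'^\vee\to K'\otimes K'^\vee\bigr)=K'\otimes_{\cO[\omega]}K'^\vee .
\end{equation*}
This is a bounded complex of projective $R$-bimodules, and evaluation is a chain map $Y'\to R$.

\begin{definition}\label{defGamma}
Put $\Theta'=\cone(Y'\to R)$, $Y=\cO Q\otimes Y'$ and $\Theta=\cO Q\otimes\Theta'=\cone(Y\to\cN)$. Define
\begin{equation*}
\Gamma=\cone\bigl(A\otimes_{\cN}Y\otimes_{\cN}A\to A\bigr).
\end{equation*}
\end{definition}

The terms of $\Gamma$ are sums of $A$ and of summands of $A\otimes_{\cO Q}A$. So they are $p$-permutation bimodules with vertices in the diagonal of $P\times P$, and they are projective on both sides.

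\begin{lemma}\label{Ptwist}
The complex $\Theta_k$ is a two-sided tilting complex, and $\Theta_k\otimes_{\cN_k}K_k\cong K_k[2]$.
\end{lemma}

\begin{proof}
It is enough to treat $\Theta'_k$ and $K'_k$, and we drop the subscript $k$. We have
\begin{equation*}
Y'\otimes_RK'=K'\otimes_{k[\omega]}\RHom(K',K').
\end{equation*}
The evaluation map to $K'$ is split by the map of $k[\omega]$-bimodules $k[\omega]\to\RHom(K',K')$. By Lemma \ref{Pobject} the cone of the latter map has a single cohomology group. It is the ideal $(\omega^3)\cong k[\omega]$, in degree $-1$. So $\Theta'\otimes_RK'\cong K'[2]$, compatibly with the action of $\omega$.

It follows that $\Theta'\otimes_R-$ restricts to an autoequivalence of the thick subcategory $\cC$ of $D^b(R)$ generated by $K'$. Its adjoint on both sides is given by $\Theta'^*$. Both $Y'$ and $Y'^*$ are built from $K'\otimes K'^\vee$, so tensoring with either sends $D^b(R)$ into $\cC$. Apply Lemma \ref{criterion} to the inclusion $R\to\Theta'$.
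\end{proof}

\begin{proposition}\label{stable}
The complexes $\Gamma$ and $\Gamma_k$ induce stable autoequivalences of $A$ and $A_k$.
\end{proposition}

\begin{proof}
We work first over $k$, and we drop the subscript. Write $\Ind=A\otimes_{\cN}-$. Let $\cC_{\cN}$ be the thick subcategory of the stable category of $\cN$ generated by the modules $U\otimes R=\cN\otimes_{kQ}U$, for $kQ$-modules $U$. It is preserved by $\Theta$ and its inverse, since these send $U\otimes R$ to $U\otimes\Theta'^{\pm1}$.

The terms of $Y$ and $Y^*$ are summands of sums of $\cN\otimes_{kQ}\cN$. So tensoring with $Y$ or $Y^*$ takes values in $\cC_{\cN}$. Moreover, if $U$ is perfect over $kQ$, then $Y\otimes_{\cN}U$ is perfect and $U$ is right orthogonal to $\cC_{\cN}$.

As an $\cN$-bimodule, $A=\cN\oplus A''$. Here $A''$ is the sum of the spaces $kP\,g$, where $g$ runs over representatives of the elements of $E/\langle z\rangle$ outside $\fS_3$. For such $g$ we have $Q\cap gQg^{-1}=1$, so $A''$ is free as a $kQ$-bimodule. Therefore $A''\otimes_{\cN}U$ is perfect over $kQ$ for all $U\in\cC_{\cN}$. From the decomposition
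\begin{equation*}
\Res\Ind U=U\oplus(A''\otimes_{\cN}U)
\end{equation*}
we now draw two conclusions. First, $\Ind$ is fully faithful on $\cC_{\cN}$, so its image $\cC$ is thick in the stable category of $A$. Second, the natural chain map $\Ind(\Theta\otimes_{\cN}U)\to\Gamma\otimes_A\Ind U$ is a stable isomorphism for $U\in\cC_{\cN}$. Hence $\Gamma$ restricts to an autoequivalence of $\cC$.

Tensoring with $A\otimes_{\cN}Y\otimes_{\cN}A$, or with its dual $A\otimes_{\cN}Y^*\otimes_{\cN}A$, takes values in $\cC$. By Lemma \ref{criterion}, $\Gamma\otimes_A-$ is an autoequivalence of the stable category.

Let $C$ be the cone of one of the counits $\Gamma\otimes_A\Gamma^*\to A$ and $\Gamma^*\otimes_A\Gamma\to A$. We have shown that $C\otimes_A\Sigma$ is perfect for every simple module $\Sigma$. So $\Sigma'\otimes_AC\otimes_A\Sigma$ has bounded cohomology for all simple right modules $\Sigma'$. As $k$ is perfect, this means that $C$ is a perfect complex of bimodules. This proves the statement over $k$. By Nakayama's lemma the two cones are perfect over $\cO$ as well.
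\end{proof}

A deformation of $kP$ need not split as a tensor product. Even so, the twist deforms with it.

\begin{proposition}\label{family}
Let $F$ be an admissible polynomial over $k[[t]]$ which reduces to $x^q$, and let $\cP$, $\cN$ and $K$ refer to $A(0,F)$. There is a biperfect complex $\widetilde Y$ of $\cN$-bimodules with a morphism $\widetilde Y\to\cN$ which reduces to $Y_k\to\cN_k$. Writing $\widetilde\Theta$ for its cone, we have the following.
\begin{enumerate}
\item $\widetilde\Theta$ is a two-sided tilting complex, and $\widetilde\Theta\otimes_{\cN}K\cong K[2]$.
\item If $U$ is an $\cN_L$-module with $\RHom(K_L,U)=0$, then $\widetilde\Theta_L\otimes U\cong U$.
\item Let $\eta\in\cP_L$ be an $\fS_3$-invariant idempotent. Then $\eta\widetilde Y_L(1-\eta)$ and $(1-\eta)\widetilde Y_L\eta$ are acyclic. If $\eta\in V\cP_L$, then $\eta\widetilde Y_L$ and $\widetilde Y_L\eta$ are acyclic.
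\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda=\cP/V\cP$. It is the quotient of $k[[t]][x_0]$ by a monic polynomial of degree $q$, so it is free over $k[[t]]$. Its reduction is identified with $kQ$. The invariants $\cP^{\fS_3}$ are central in $\cN$ and map onto $\Lambda$. An invariant in $V\cP$ is the image of an invariant of $V\otimes\cP$, and exterior multiplication by the latter is a homotopy from its action on $K$ to zero. So $\Lambda$ maps to the centre of $\End(K)$.

By Lemma \ref{Pobject} and Theorem \ref{Rickard}, the complex $K$ has no self-extensions in non-zero degrees, and $\omega$ lifts to $\End(K)$. We obtain a homomorphism $\Lambda[\omega]\to\End(K)^{\op}$, where $\Lambda[\omega]$ is the polynomial ring. Let $\cK$ be the complex of $\cN$-$\Lambda[\omega]$-bimodules given by Theorem \ref{Keller}. Put
\begin{equation*}
\widetilde Y=\cK\otimes_{\Lambda[\omega]}\RHom_{\cN}(\cK,\cN),
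\end{equation*}
with the evaluation morphism to $\cN$. By uniqueness in Theorem \ref{Keller}, $\cK_k$ is isomorphic to $kQ\otimes K'_k$ as a complex of bimodules. So $\widetilde Y\to\cN$ reduces to $Y_k\to\cN_k$.

The cohomology of $\widetilde Y$ is bounded above and finitely generated over $k[[t]]$ in each degree. By Nakayama's lemma and Lemma \ref{Ptwist}, $\widetilde Y$ is biperfect and $\widetilde\Theta$ is a two-sided tilting complex. Both $\widetilde\Theta\otimes K$ and $K[2]$ are perfect complexes with reduction $K_k[2]$, so they are isomorphic. This proves 1.

Statement 2 holds because $\widetilde Y_L\otimes U=\cK_L\otimes_{\Lambda_L[\omega]}\RHom(\cK_L,U)$. For 3, note that $\eta$ acts on the cohomology of $\cK_L$ and of its dual in the same way as its image $\bar\eta\in\Lambda_L$. So $\eta\widetilde Y_L$ and $\widetilde Y_L\eta$ are both the summand of $\widetilde Y_L$ cut out by $\bar\eta$.
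\end{proof}

\subsection{Main result and proof}

From now until the theorem we fix $m\geq1$, and we \emph{assume that $\Gamma_k^{\otimes m}$ is stably isomorphic to a two-sided tilting complex $X$}. Let $T$ be the left restriction of $X^{-1}$.

We first spread $T$ over all the algebras $A(b,F)$. Let $S$ be the power series ring over $k$ in $b$ and in the finitely many coefficients of $F-x^q$, for a general admissible $F$. By Proposition \ref{basis} the universal algebra $A(b,F)$ is free over $S$, with reduction $A_k$. By Theorem \ref{Rickard}, $T$ is the reduction of a tilting complex over it.

Now let $B'$ be a commutative $k$-algebra with an element $b$ and an admissible polynomial $F$. Put $B'((t))=B'[[t]][t^{-1}]$ and
\begin{equation*}
F^t(x;x_1,x_2,x_3)=t^qF(x/t;x_1/t,x_2/t,x_3/t).
\end{equation*}
The pair $(tb,F^t)$ is congruent to $(0,x^q)$ modulo $t$, so it defines a homomorphism $S\to B'[[t]]$. After inverting $t$, rescaling the $x_i$ by $t$ identifies $A(tb,F^t)$ with $A(b,F)_{B'((t))}$. Base change therefore gives a tilting complex
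\begin{equation*}
T(B',b,F)\quad\text{over}\quad A(b,F)_{B'((t))},
\end{equation*}
and this is compatible with homomorphisms of triples $(B',b,F)$. For a complex $U$ over $A(b,F)$ we write
\begin{equation*}
\Phi(U)=\RHom\bigl(T(B',b,F),U_{B'((t))}\bigr).
\end{equation*}

For the triple $(k,0,F_1)$ the stable equivalence determines $\Phi$ on the two blocks that we need.

\begin{proposition}\label{fibre}
The complex $\Phi(\widehat M_+)$ has cohomology only in degrees $\leq-2m$. The complex $\Phi(W_-)$ has cohomology only in degree $0$.
\end{proposition}

\begin{proof}
Let $\cA=A(0,F_1^t)$ over $k[[t]]$. We identify $\cA_L$ with $(A_1)_L$ by rescaling, and this identifies their Koszul complexes $K$. With the notation of Proposition \ref{family}, put
\begin{equation*}
\widetilde\Gamma=\cone\bigl(\cA\otimes_{\cN}\widetilde Y\otimes_{\cN}\cA\to\cA\bigr).
\end{equation*}
It is biperfect and reduces to $\Gamma_k$. By Proposition \ref{transport}, $\widetilde\Gamma^{\otimes m}$ is stably isomorphic to a two-sided tilting complex $\widetilde X$. Furthermore $\widetilde X_L\otimes U_L$ and $\Phi(U)$ have cohomology in the same degrees, for every complex $U$ over $A_1$.

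Fix a sign, and write $\eps=\eps_\pm$ and $e=e_\pm$. Both idempotents are $\fS_3$-invariant. The other three points in the orbit of $\pm(1,1,1)$ do not lie on the line $x_1=x_2=x_3$, so $e-\eps\in V\cP_L$. By Proposition \ref{family}(3), both $e\widetilde Y_L$ and $\widetilde Y_Le$ reduce to $\eps\widetilde Y_L\eps$. As $\eps\cA_L\eps=\eps\cN_L$, we deduce that $\widetilde\Gamma_L$ is the direct sum of $e\widetilde\Gamma_Le$ and $(1-e)\widetilde\Gamma_L(1-e)$, and that
\begin{equation*}
\eps\widetilde\Gamma_L\eps\cong\eps\widetilde\Theta_L .
\end{equation*}
In particular $e\widetilde\Gamma_Le$ is a two-sided tilting complex for $e\cA_L$.

The summands $(1-e)\widetilde X_Le$ and $e\widetilde X_L(1-e)$ are now perfect complexes of bimodules. Each of them is a two-sided tilting complex between sums of blocks, so these blocks are semisimple. But $e\cA_L$ has no semisimple block by Lemma \ref{product}, so both summands vanish. Hence
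\begin{equation*}
\eps\widetilde X_L\eps\otimes(\eps\widetilde\Theta_L)^{\otimes-m}
\end{equation*}
is a two-sided tilting complex for $\eps\cN_L$, and it is stably isomorphic to $\eps\cN_L$. By Lemmas \ref{product} and \ref{faithful} it is an invertible bimodule.

We conclude that, for a complex $U$ over $eA_1$, the complexes $\Phi(U)$ and $\widetilde\Theta_L^{\otimes m}\otimes\eps U_L$ have cohomology in the same degrees. The twist $\widetilde\Theta_L^{\otimes m}$ sends $\eps_+K_L$ to $\eps_+K_L[2m]$, which lies in degrees $\leq-2m$. So the first statement follows from Lemma \ref{plus}. The second follows from Lemma \ref{minus} and Proposition \ref{family}(2).
\end{proof}

It remains to use the fact that $\sigma_+$ and $\sigma_-$ lie on one irreducible curve.

\begin{theorem}\label{main}
Let $p\geq5$ be a prime and let $q\geq19$ be a power of $p$. Let $A$ be the non-principal block of $\cO[(\Z/q)^3\rtimes GL_2(3)]$. The complex $\Gamma$ of $p$-permutation bimodules in Definition \ref{defGamma} induces a stable autoequivalence of $A$, and no non-zero power of this autoequivalence lifts to a derived equivalence. The same holds over $k$.
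\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{stable}. A lift over $\cO$ reduces to a lift over $k$, and the inverse of a lift is a lift of the inverse. So it is enough to contradict the assumption made at the start of this subsection.

Take the curve $B$ and the polynomial $F$ of (\ref{defF}). Let $\Omega$ be the field of fractions of the domain $D((t))$. Since $B\to D$ is injective, $\Omega$ contains $B((t))$.

As $\cH$ is noetherian, we can represent $\widehat M$ by a bounded above complex of finitely generated projective $A(b,F)$-modules. Then $\Phi(\widehat M)$ is a bounded above complex of finitely generated projective $B((t))$-modules. Its base change along the surjection $B((t))\to L$ induced by $\sigma_+$ is $\Phi(\widehat M_+)$. Localise at the kernel, and apply Nakayama's lemma and Proposition \ref{fibre}. We find that
\begin{equation}\label{one}
\Phi(\widehat M)_\Omega\ \text{ has cohomology only in degrees }\leq-2m .
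\end{equation}
Similarly $\Phi(W)$ is a bounded complex of finitely generated projective $D((t))$-modules. Its base change along the surjection $D((t))\to L$ given by $b\mapsto0$ is $\Phi(W_-)$. So
\begin{equation}\label{two}
\Phi(W)_\Omega\ \text{ has cohomology only in degree }0 .
\end{equation}

The complexes $T(B,b,F)$ and $T(D,b,F)$ have the same base change $T_\Omega$ to $\Omega$, which is a tilting complex over $A(b,F)_\Omega$. By (\ref{one}) and (\ref{two}), the derived equivalence $\RHom(T_\Omega,-)$ sends $\widehat M_\Omega$ to negative degrees and $W_\Omega$ to degree $0$. Hence there is no non-zero morphism $\widehat M_\Omega\to W_\Omega$ in the derived category of $A(b,F)_\Omega$. But by adjunction
\begin{equation*}
\Hom(\widehat M_\Omega,W_\Omega)=\Hom_{\cH_\Omega}(M_\Omega,W_\Omega),
\end{equation*}
and this is non-zero by Lemma \ref{minus}. This is the required contradiction.
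\end{proof}

The ring $\cO$ may be as large as we like. So we obtain the following.

\begin{corollary}
Rouquier's question has a negative answer for every prime $p\geq5$. For $p\geq19$ it has a negative answer for a block with elementary abelian defect group of order $p^3$. For the blocks of Theorem \ref{main}, the image of the derived Picard group has infinite index in the stable Picard group.
\end{corollary}

\section{Examples}

\subsection{The smallest cases}

The smallest group covered by Theorem \ref{main} is $C_{19}^3\rtimes GL_2(3)$ with $p=19$, and for $p=5$ it is $C_{25}^3\rtimes GL_2(3)$. Over a splitting field each of our blocks has three simple modules, of dimensions $2$, $2$ and $4$. The bound $q\geq19$ comes from the choice of $F$ in (\ref{defF}) and from Lemma \ref{product}, and we do not claim that it is sharp.

The complex $Y'$ is the cone of an endomorphism. So $\Gamma$ has the same class as $A$ in the Grothendieck group of $p$-permutation bimodules. It therefore acts as the identity on characters, and no obstruction to lifting it can be read from that class.

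\subsection{The two points of the curve}

The following table summarises what happens to $M$ over $b=0$.
\begin{center}
\begin{tabular}{|l||c|c|}\hline
point of the curve & $\sigma_+$ & $\sigma_-$\\ \hline
$(u_1,u_2,u_3)$ & $(1,1,1)$ & $(-1,-1,-1)$\\ \hline
action of $\fS_3$ on $v$ & trivial & sign\\ \hline
object considered & $\widehat M_+$, built from $K$ & $W_-$, orthogonal to $K$\\ \hline
effect of the twist & shifted by $2$ & fixed\\ \hline
\end{tabular}
\end{center}
The stable equivalence uses the trivial character of $\fS_3$ at both ends of the line $x_1=x_2=x_3$. Moving along the curve exchanges the trivial character at one end with the sign character at the other, and a tilting complex has to respect this exchange.

The square roots $u_i$ are forced by the term $c_ic_{i+1}$ in (\ref{cross}). For the ordinary degenerate affine Hecke algebra, the corresponding module has $x_i$ acting by $1+(i-1)b$, and there is only one point over $b=0$. This is where the argument uses the non-principal block. Whether a principal block with abelian defect group can have a stable equivalence which does not lift remains open.

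\end{document}
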